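# Weakly coupled polarons do not bind

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider $N$ Fröhlich polarons with coupling constant $\alpha$ and Coulomb repulsion in the physical range $U\ge2\alpha$. We prove that below a universal coupling constant no number of electrons can bind. In particular, there is no bipolaron at weak coupling. For bosons, the repulsion needed to prevent all binding exceeds $2\alpha$ by an amount of exact order $\alpha^3$, and at $U=2\alpha$ binding begins at a particle number of exact order $\alpha^{-5/2}$. For $U=2\alpha$ and every $\alpha$, we prove stability of matter for electrons and the $N^{7/5}$ law for bosons. This answers questions of Frank, Lieb, Seiringer and Thomas.

## 1. Introduction and results

Let $\mathcal F$ be the bosonic Fock space over $L^2(\mathbb R^3)$, with vacuum $\Omega$ and number operator $\mathcal N$. The $N$-polaron Hamiltonian on $L^2(\mathbb R^{3N})\otimes\mathcal F$ is

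$$H_U=\sum_{i=1}^N\big(-\Delta_i-\sqrt\alpha\,\phi(x_i)\big)+\mathcal N+\sum_{i<j}\frac U{|x_i-x_j|},\qquad \phi(x)=\frac1{\sqrt2\,\pi}\int\frac{dk}{|k|}\big(e^{ikx}a_k+e^{-ikx}a_k^*\big).$$

It is defined on the form domain of $-\Delta+\mathcal N$. Let $E_N(\alpha,U)$ be the bottom of its spectrum, and let $E_N^{\rm el}(\alpha,U)$ be the same quantity for spin-$\frac12$ fermions. Moving the particles apart gives [GM, FLST]

$$E_N(\alpha,U)\le E_N^{\rm el}(\alpha,U)\le NE_1(\alpha).$$

There is *no binding* when the energy equals $NE_1(\alpha)$.

For bosons with $U=0$ and $\alpha\sim1/N$, the phonon field becomes classical and the system follows the Landau–Pekar equations. This was shown by Leopold, Mitrouskas and Seiringer [LMS] and, for general finite-energy states, by Gautier [G]. A static classical field produces the pair attraction $-2\alpha/|x-y|$, while real electrons have $U>2\alpha$. Mean-field theory therefore predicts that polarons never bind. At strong coupling this prediction is false (see [FLST, §1]). We determine when it is true at weak coupling, for the quantized field and arbitrary $N$.

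### Previous results

Put $U_c(\alpha)=\inf\{U: E_N(\alpha,U)=NE_1(\alpha)\text{ for all }N\}$.

- Griesemer and Møller [GM] proved that fermions collapse, with energy of order $-N^{7/3}$, when $U<2\alpha$. At $U=2\alpha$ they proved a lower bound linear in $N$ for fermions in the Pekar–Tomasevich approximation, where the field is classical.
- Frank, Lieb, Seiringer and Thomas [FLST] proved a linear lower bound for $U>2\alpha$, with a constant that diverges as $U\downarrow2\alpha$. They also proved that $U_c(\alpha)<\infty$, and that two polarons do not bind if $U\ge53.2\,\alpha$.
- Benguria, Frank and Lieb [BFL] proved that the bosonic Pekar–Tomasevich energy at $U=2\alpha$ is of order $-N^{7/5}$.

The following open problems are stated in [FLST, §1]; see also [FLST2].

1. Prove that for small $\alpha$ there is no bipolaron for any $U\ge2\alpha$.
2. Prove that $U_c(\alpha)$ is linear in $\alpha$ for small $\alpha$.
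3. Decide whether the energy per particle is bounded at $U=2\alpha$.

The trial states of [BFL] answer Problem 3 negatively for bosons. To my knowledge, Problems 1 and 2 have remained open, as have the electronic case of Problem 3 and the matching bosonic lower bound.

### New results

Throughout, $c$, $C$ and $\alpha_0$ are positive universal constants. In particular, they do not depend on $N$.

**Theorem 1 (Electrons).** If $\alpha\le\alpha_0$, then $E_N^{\rm el}(\alpha,U)=NE_1(\alpha)$ for all $U\ge2\alpha$ and all $N$.

**Theorem 2 (No statistics).** Let $\alpha\le\alpha_0$.

(a) $2\alpha+c\alpha^3\le U_c(\alpha)\le2\alpha+C\alpha^3$.

(b) If $N\le c\alpha^{-5/2}$, then $E_N(\alpha,U)=NE_1(\alpha)$ for all $U\ge2\alpha$. If $N\ge C\alpha^{-5/2}$, then $E_N(\alpha,2\alpha)<NE_1(\alpha)$.

**Theorem 3 (The neutral case).** For all $\alpha>0$ and all $N$,

$$E_N^{\rm el}(\alpha,2\alpha)\ge-C(\alpha+\alpha^2)N,\qquad c\le\frac{-E_N(\alpha,2\alpha)}{\alpha N+\alpha^2N^{7/5}}\le C .$$

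The upper bounds on the energy come from the symmetric trial states of [BFL], so the statements about $E_N$ hold for bosons too. The lower bounds are the new part. We do not compute $\alpha_0$ or the sharp constants.

**Method.** Binding is a question of exact equality, so no error per particle is allowed. We therefore compare with $N$ independent, fully dressed polarons. At $U=2\alpha$, a Haar expansion in time writes their interaction as a sum of Coulomb energies of neutral charge distributions, one for each particle and each time window. Reversing one path inside a window flips the sign of its charge. We show that one may average over these flips. Each window then becomes a classical charge-symmetric Coulomb gas, for which we prove a bound of Debye–Hückel type (compare [K]).

### Standard facts

We use the following; see [LY, FLST, DS].

- $\pm\phi(x)\le C(-\Delta+\mathcal N+1)$.
- $E_1$ is continuous, and $-\alpha-\alpha^2/3\le E_1(\alpha)\le-c(\alpha+\alpha^2)$.
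- Let $P_f$ be the field momentum. Conjugation by $e^{ixP_f}$ decomposes the one-polaron Hamiltonian into the fibers $h(P)=(P-P_f)^2+\mathcal N-\sqrt\alpha\,\phi(0)$, and $E_1=\inf\operatorname{spec}h(0)$.

We also use the Feynman–Kac formulas for these operators [HM, LHB, DS], stated below where needed. In the Schrödinger representation $\mathcal F=L^2(Q)$, in which $\Omega=1$, the semigroups preserve positivity. Hence the spectral measure of any strictly positive vector reaches the bottom of the spectrum.

## 2. The main estimate

Write $X=(x_1,\dots,x_N)$ and $x_{ij}=x_i-x_j$. Let $|\Psi|(X)$ be the Fock norm of $\Psi(X)$. Put

$$w(x)=(1+|x|^2)^{-3},\qquad \rho_i(r)=\rho_i(r;X)=\sum_{j\ne i}w(x_{ij}/r),\qquad r_n=2^{-n/2}\quad(n\ge0).$$

Note that $\sum r_n<7/2$. For weights with $p_n\ge r_n/7$ and $\sum p_n\le1$, define

$$W=\sum_iW_i,\qquad W_i=C_0\sum_{n\ge0}\min\Big\{\frac\alpha{r_n},\ \frac{\alpha^2}{p_n}\rho_i(r_n)\Big\}.\tag{2.1}$$

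For $\alpha\le 1$ we have $0\le W\le C\sum_{i<j}|x_{ij}|^{-1}$.

To treat electrons we must allow different masses. For $\kappa\in[\frac14,1]^N$, let $H^\kappa$ be $H_{2\alpha}$ with $-\Delta_i$ replaced by $-\kappa_i\Delta_i$. By scaling, the operator $h_i=-\kappa_i\Delta-\sqrt\alpha\,\phi(x)+\mathcal N$ has ground state energy $e_i=E_1(\alpha/\sqrt{\kappa_i})$.

**Theorem 4.** There are universal $\alpha_0,C_0>0$ such that, for $\alpha\le\alpha_0$, all $N$, $\kappa$, $(p_n)$ as above, and all $\Psi$ in the form domain,

$$\Big\langle\Psi,\Big(H^\kappa-\sum_ie_i\Big)\Psi\Big\rangle\ \ge\ \frac1{24}\int\big|\nabla|\Psi|\big|^2-\int W|\Psi|^2 .$$

We prove this in Sections 2–5, always with $\alpha$ sufficiently small.

Fix $T>0$ and let $F(X)=e^{-\pi|X|^2}$. Under $\mathbb W$, let the $x_i(t)$ be independent Brownian motions with generators $\kappa_i\Delta$, with $X(0)$ of density $F$. Define

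$$S_T(x)=\alpha\iint_{0<s<t<T}\frac{e^{-(t-s)}\,ds\,dt}{|x(t)-x(s)|},\qquad d\mathbb M=F(X(T))\prod_ie^{S_T(x_i)+Te_i}\,d\mathbb W .$$

The measure $\mathbb M$ describes $N$ polarons, each with its own field. It is invariant under $t\mapsto T-t$.

For $\kappa_i=1$ the fiber Feynman–Kac formula reads $\mathbb E_{\mathbb W}e^{S_T(x_i)}=\langle\Omega,e^{-Th(0)}\Omega\rangle$. By scaling,

$$Z_T^i:=\mathbb E_{\mathbb W}\,e^{S_T(x_i)}\le e^{-Te_i}.\tag{2.2}$$

So $\mathbb M\le\mathbb P$, where $d\mathbb P=\prod_i(e^{S_T(x_i)}/Z_T^i)\,d\mathbb W$. Under the probability measure $\mathbb P$ the paths are independent.

Call a path functional $A$ **admissible** if $\int e^A\,d\mathbb M\le1$. Zero is admissible, and so is any functional below an admissible one. By Jensen's inequality and Fatou's lemma, admissibility is preserved by averages of total weight at most one and by lower limits.

Put $v(s,t)=\sum_{i\ne j}|x_i(s)-x_j(t)|^{-1}$. For bounded continuous $V$, the Feynman–Kac formula states

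$$\big\langle F\otimes\Omega,\,e^{-T(H^\kappa+W+V-\sum e_i)}F\otimes\Omega\big\rangle=\int\exp\Big(A_T-\int_0^T(W+V)(X(t))\,dt\Big)d\mathbb M,\tag{2.3}$$

where

$$A_T=\frac\alpha2\iint_{[0,T]^2}e^{-|t-s|}v(s,t)\,ds\,dt-\alpha\int_0^Tv(t,t)\,dt .$$

## 3. Three properties of independent polarons

Let $K=\sum_i(h_i-e_i)$, acting on $\bigotimes_i(L^2(\mathbb R^3)\otimes\mathcal F)$.

### 3.1 Kinetic energy

**Lemma 5.** If $V$ is bounded and continuous and $-\frac18\Delta+V\ge0$ on $L^2(\mathbb R^{3N})$, then $-\int_0^TV(X(t))\,dt$ is admissible.

*Proof.* We first prove a dressed version of the Hoffmann-Ostenhof inequality. For one polaron with $\kappa=1$ and Hamiltonian $h$,

$$\langle\Psi,(h-E_1)\Psi\rangle\ge\tfrac12\int\big|\nabla|\Psi|\big|^2.\tag{3.1}$$

With $\delta=C\sqrt\alpha\le1/20$ we have

$$h(P)\ge(1-\delta)\big((P-P_f)^2+\mathcal N\big)-\delta .$$

Thus $h(0)\ge1-2\delta$ on $\Omega^\perp$, whereas $E_1\le0$. So $E_1$ is a simple eigenvalue of $h(0)$. Its normalized eigenvector $\Phi$ satisfies $\langle\Phi,(P_f^2+\mathcal N)\Phi\rangle\le2\delta$. By reflection symmetry, $\langle\Phi,P_f\Phi\rangle=0$.

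Write $\psi=a\Phi+\chi$ with $\chi\perp\Phi$. Then $|\langle\Omega,\chi\rangle|^2\le2\delta\|\chi\|^2$, so $\langle\chi,\mathcal N\chi\rangle\ge(1-2\delta)\|\chi\|^2$. Since $h(P)=h(0)+P^2-2P\cdot P_f$,

$$\begin{aligned}\langle\psi,(h(P)-E_1)\psi\rangle&\ge P^2|a|^2-4\sqrt{2\delta}\,|P||a|\|\chi\|+(1-\delta)\|(P-P_f)\chi\|^2+(1-4\delta)\|\chi\|^2\\&\ge\tfrac12\big(P^2|a|^2+\|(P-P_f)\chi\|^2\big).\end{aligned}$$

In position space, write $e^{ixP_f}\Psi(x)=a(x)\Phi+\chi(x)$. The last expression integrates to half the Dirichlet energy of $x\mapsto(a(x),e^{-ixP_f}\chi(x))$. This function has pointwise norm $|\Psi|$, which proves (3.1).

By scaling, (3.1) holds for $h_i-e_i$ with constant $\kappa_i/2\ge\frac18$. It extends to functions with values in $\mathcal F\otimes\mathcal H$, for any separable Hilbert space $\mathcal H$, because $|\nabla(\sum f_k^2)^{1/2}|^2\le\sum|\nabla f_k|^2$. Hence $K+V\ge0$, and

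$$\int e^{-\int_0^TV}d\mathbb M=\langle F\otimes\Omega^{\otimes N},e^{-T(K+V)}F\otimes\Omega^{\otimes N}\rangle\le\|F\|_2^2\le1.\qquad\square$$

### 3.2 Reversing individual paths

A *window* is an interval $J\subset[0,T]$, and $m_J$ denotes its midpoint. To *reverse* $x_i$ in $J$ is to replace $x_i(t)$ by $x_i(2m_J-t)$ for $t\in J$.

**Lemma 6.** Let $\mathcal J$ be a finite family of windows with disjoint interiors. For $J\in\mathcal J$, let $G_J\ge0$ be a function of $X|_J$. Suppose that its average over the $2^N$ ways of reversing a subset of the paths is at most $1$. Then

$$\int\prod_{J\in\mathcal J}G_J^{1/2}\,d\mathbb M\le1 .$$

*Proof.* Multiply the form factor by $e^{-\eta k^2}$, keeping the numbers $e_i$ fixed. In $S_T$ this replaces $|x|^{-1}$ by a Gaussian smoothing, which increases to $|x|^{-1}$ as $\eta\downarrow0$. By monotone convergence it suffices to treat $\eta>0$. The cutoff decreases the path integrals, so we still have $h_i\ge e_i$.

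In the Schrödinger representation, $-\mathcal N$ generates a reversible Ornstein–Uhlenbeck process. Take independent copies $\xi_i$ and put $z_i=(x_i,\xi_i)$. The Feynman–Kac–Nelson formula [LHB] is

$$e^{-aK}g(Z)=\int g(\omega(a))\,\mathbb K_Z(d\omega).$$

Here $\mathbb K_Z$ is the law of $(z_1,\dots,z_N)$ on $[0,a]$, started at $Z$ and weighted by $\prod_i\exp\int_0^a(\sqrt\alpha\,\phi(z_i(t))+e_i)\,dt$. It is a product measure over $i$.

Let $J$ have length $2a$. Describe the process in $J$ by its left half $\omega$, run backwards from $m_J$, and its right half $\omega'$. Define an operator $\mathsf T_J$ by

$$\langle g,\mathsf T_Jg'\rangle=\int dZ\iint g(\omega(a))\,g'(\omega'(a))\,G_J(\omega,\omega')^{1/2}\,\mathbb K_Z(d\omega)\mathbb K_Z(d\omega').$$

By reversibility and the Markov property, the integral in the lemma is the expectation, in $F\otimes\Omega^{\otimes N}$, of a product of operators $\mathsf T_J$ and contractions $e^{-tK}$. So it suffices to prove $\|\mathsf T_J\|\le1$.

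For $\delta>0$ let $u=\bigotimes_i(h_i-e_i+\delta)^{-1}f$, where $f\in L^2$ is strictly positive. Then $u>0$ almost everywhere and $e^{-aK}u\le qu$, with $q=e^{aN\delta}$. The measure

$$\mathbb Q_Z(d\omega)=\frac{u(\omega(a))}{u(Z)}\,\mathbb K_Z(d\omega)$$

is a product over $i$ and has mass at most $q$. Hence $\mathbb Q_Z\otimes\mathbb Q_Z$ is invariant under each exchange $\omega_i\leftrightarrow\omega_i'$. This exchange reverses $x_i$, so $\iint G_J\,d\mathbb Q_Z\,d\mathbb Q_Z\le q^2$.

For $g,g'\ge0$, Cauchy–Schwarz now gives

$$\langle g,\mathsf T_Jg'\rangle\le q\int u\,\big(e^{-aK}(g^2/u)\big)^{1/2}\big(e^{-aK}(g'^2/u)\big)^{1/2}dZ\le q^2\|g\|\,\|g'\| .$$

In the last step we used $\int u\,e^{-aK}(g^2/u)=\int(g^2/u)\,e^{-aK}u\le q\|g\|^2$. Let $\delta\downarrow0$. $\square$

### 3.3 Conditional moments

Let $\mathscr G_m$ be the $\sigma$-algebra of the paths up to time $m$.

**Lemma 7.** If $g\ge0$ depends only on the increments of $x_i$ in $[m,m+a]\subset[0,T]$, then

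$$\mathbb E_{\mathbb P}[g\mid\mathscr G_m]\le Ce^{a/4}\|g\|_{L^2(\mathbb W)} .$$

*Proof.* Drop the index $i$, and write $\mathbb E$ for Brownian expectation. Itô's formula for $|x(t)-y|$ gives

$$2\kappa\int_0^1\frac{dt}{|x(t)-y|}\le|x(1)-x(0)|+\sqrt{2\kappa}\,|\zeta|,$$

with $\zeta$ a standard Gaussian. So, uniformly in $y$ and $x(0)$,

$$\mathbb E\exp\Big(\lambda\int_0^1\frac{dt}{|x(t)-y|}\Big)\le e^{C(\lambda+\lambda^2)}\qquad(\lambda\ge0).\tag{3.2}$$

For a positive measure $\sigma$ of mass at most one, put $V_\sigma=|\cdot|^{-1}*\sigma$ and

$$\sigma_t=e^{-t}\sigma+\int_0^te^{-(t-s)}\delta_{x(s)}\,ds,\qquad \Lambda_T(\lambda)=\sup_{\sigma,\,x(0)}\mathbb E\exp\Big(\lambda\int_0^TV_{\sigma_t}(x(t))\,dt\Big).$$

The pair $(x(t),\sigma_t)$ is Markov, and $\sigma_t$ has mass at most one. Moreover,

$$\int_0^1V_{\sigma_t}(x(t))\,dt\le\int\sigma(dy)\int_0^1\frac{dt}{|x(t)-y|}+\int_0^1ds\int_s^{s+1}\frac{dt}{|x(t)-x(s)|}.$$

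Jensen's inequality, (3.2) and the Markov property give

$$\Lambda_T(\lambda)\le e^{C(\lambda+\lambda^2)(1+T)}.\tag{3.3}$$

Let $k(t)=\alpha e^{-t}V_\sigma(x(t))$, so that $\alpha\int_0^TV_{\sigma_t}(x(t))\,dt=S_T+\int_0^Tk$. Insert

$$e^{\int_0^Tk}=1+\int_0^Tk(t)e^{\int_t^Tk}\,dt$$

and condition at time $t$. This yields

$$\Lambda_T(\alpha)\le Z_T+\Lambda_T(\alpha)\sup_{\sigma,\,x(0)}\int_0^\infty\mathbb E\big[k(t)e^{S_t}\big]\,dt .$$

We have $\|k(t)\|_2\le C\alpha e^{-t}t^{-1/2}$, and $\|e^{S_t}\|_2\le e^{C\alpha(1+t)}$ by (3.3). So the last integral is at most $C\alpha$, and $\Lambda_T(\alpha)\le2Z_T$ for all $T$.

Finally,

$$\mathbb E_{\mathbb P}[g\mid\mathscr G_m]=\frac{\mathbb E[g\,e^{S_T-S_m}\mid\mathscr G_m]}{\mathbb E[e^{S_T-S_m}\mid\mathscr G_m]}\le\frac{\|g\|_2\,\Lambda_a(2\alpha)^{1/2}\,\Lambda_{T-m-a}(\alpha)}{Z_{T-m-a}} .$$

In the numerator we conditioned at time $m+a$ and used Cauchy–Schwarz. In the denominator we kept only the self-interaction of $[m+a,T]$. Now apply (3.3). $\square$

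## 4. Coulomb energy with random signs

Let $\operatorname{Av}$ denote the average over $\varepsilon\in\{\pm1\}^N$. The next lemma uses the classical comparison of random signs with Gaussians.

**Lemma 8.** Let $u_1,\dots,u_N$ be vectors in a real Hilbert space. Let $\mathcal S$ be a set of indices on which $\|u_i\|^2\le1/(2\pi)$. Then

$$\log\operatorname{Av}\exp\Big(-\sum_{i\ne j}\varepsilon_i\varepsilon_j\langle u_i,u_j\rangle\Big)\le\sum_{i\notin\mathcal S}\|u_i\|^2+\frac{\pi^2}2\sum_{i,j\in\mathcal S,\ i\ne j}\langle u_i,u_j\rangle^2 .$$

*Proof.* Fix the signs outside $\mathcal S$ and put $\xi=\sum_{i\notin\mathcal S}\varepsilon_iu_i$. The exponent equals $\sum_{i\notin\mathcal S}\|u_i\|^2+q(\varepsilon)$, where

$$q(t)=\sum_{i\in\mathcal S}t_i^2\|u_i\|^2-\Big\|\xi+\sum_{i\in\mathcal S}t_iu_i\Big\|^2 .$$

The function $q$ is affine in each $t_i$. Let the $t_i$ be independent centered Gaussians of variance $\pi/2$, so that $\mathbb E|t_i|=1$. Jensen's inequality, conditionally on their signs, gives $\operatorname{Av}e^{q}\le\mathbb Ee^{q(t)}$.

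Since $\|u_i\|^2<1/\pi$, the density of $t$ times $\exp\sum t_i^2\|u_i\|^2$ is a multiple of a centered Gaussian density. Completing the square shows that $\mathbb Ee^{q(t)}$ is largest when $\xi=0$. There it equals $\det(1+\pi\mathsf G)^{-1/2}$, where $\mathsf G$ is the Gram matrix of $(u_i)_{i\in\mathcal S}$ with its diagonal set to zero.

We have $\pi\mathsf G\ge-\frac12$ and $\operatorname{tr}\mathsf G=0$. Conclude with $-\log(1+x)\le-x+x^2$, which holds for $x\ge-\frac12$. $\square$

Let $D(\mu,\nu)=\iint|x-y|^{-1}\mu(dx)\nu(dy)$ be the Coulomb inner product.

**Lemma 9.** Let $\nu_1,\dots,\nu_N$ be real measures with total mass zero and total variation at most one. Let $z_i\in\mathbb R^3$ and $Y_i\ge1$. Assume that:

- $D(|\nu_i|,|\nu_i|)\le Y_i$;
- $\nu_i$ is carried by a compact set $\Gamma_i\subset\overline B(z_i,Y_i)$;
- $\Gamma_i$ is covered by at most $Y_i$ closed unit balls.

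Put $\rho_i=\sum_{j\ne i}w(z_i-z_j)$. Then, for $0<\beta\le1/(2\pi)$,

$$\log\operatorname{Av}\exp\Big(-\beta\sum_{i\ne j}\varepsilon_i\varepsilon_jD(\nu_i,\nu_j)\Big)\le C\beta\sum_iY_i^2\min\{1,\beta\rho_iY_i^7\}.\tag{4.1}$$

*Proof.* For $i\ne j$ and $Y=\max(Y_i,Y_j)$ we have

$$D(\nu_i,\nu_j)^2\le CY^8\,w(z_i-z_j).\tag{4.2}$$

Indeed, if $|z_i-z_j|\le4Y$, use $|D(\nu_i,\nu_j)|\le Y$. Otherwise, neutrality and Taylor's formula give $|D(\nu_i,\nu_j)|\le CY^2|z_i-z_j|^{-3}$.

Call $i$

- *heavy* if $\beta Y_i>1/(2\pi)$;
- *touched* by $j\ne i$ if $\operatorname{dist}(\Gamma_i,\Gamma_j)\le2$;
- *crowded* if $|z_i-z_j|\le10Y_i$ for some $j\ne i$.

As in Onsager's argument [O], convolve each untouched $\nu_i$ with the uniform probability measure on the unit sphere. By Newton's theorem this changes no $D(\nu_i,\nu_j)$ with $i\ne j$. Afterwards $D(\nu_i,\nu_i)\le1$ for untouched $i$.

Let $\mathcal C$ be the set of heavy crowded indices. For $i\in\mathcal C$ we have $\rho_i\ge cY_i^{-6}$, and hence $\beta\rho_iY_i^7\ge c$.

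Let $\mathcal T$ be the set of heavy, touched, uncrowded indices. If $i\in\mathcal T$ is touched by $j$, then

$$10Y_i<|z_i-z_j|\le3Y_i+Y_j .$$

So $Y_j>7Y_i$ and $j\in\mathcal C$. The sets $\Gamma_i$ with $i\in\mathcal T$ are at mutual distance greater than $8$, so each unit ball is within distance $2$ of at most one of them. Hence $j$ touches at most $Y_j$ members of $\mathcal T$, and

$$\sum_{i\in\mathcal T}Y_i\le\sum_{j\in\mathcal C}Y_j^2 .\tag{4.3}$$

Apply Lemma 8 with $u_i=\sqrt\beta\,\nu_i$ and

$$\mathcal S=\{i\notin\mathcal C\cup\mathcal T:\ \beta\rho_iY_i^7\le1\}.$$

Every $i\in\mathcal S$ is untouched or not heavy, so the hypothesis of that lemma holds. By (4.3), the sum $\beta\sum_{i\notin\mathcal S}Y_i$ is bounded by the right side of (4.1). By (4.2), the remaining term is at most $C\beta^2\sum_{i\in\mathcal S}Y_i^8\rho_i$, which obeys the same bound. $\square$

## 5. Proof of Theorem 4

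### 5.1 One time scale

For a window $J$ of length $\ell$, define

$$\nu_{i,J}=\int_0^{1/2}\big(\delta_{x_i(m_J+\ell u)/\sqrt\ell}-\delta_{x_i(m_J-\ell u)/\sqrt\ell}\big)\,du,\qquad \mathcal E_J=\sum_{i\ne j}D(\nu_{i,J},\nu_{j,J}).$$

Reversing $x_i$ in $J$ changes the sign of $\nu_{i,J}$.

**Proposition 10.** There are universal $\beta_0,C_1>0$ with the following property. If $\beta\le\beta_0$ and $\mathcal J$ is a family of windows of length $\ell$ with disjoint interiors, then

$$-\beta\sum_{J\in\mathcal J}\Big(\mathcal E_J+C_1e^{\ell/8}\sum_i\min\big\{1,\beta\rho_i(\sqrt\ell;X(m_J))\big\}\Big)\tag{5.1}$$

is admissible.

*Proof.* Fix $i$ and $J$. Let $b^\pm(u)=(x_i(m_J\pm\ell u)-x_i(m_J))/\sqrt\ell$ for $0\le u\le\frac12$, and put

$$Q^\pm=\iint_{[0,1/2]^2}\frac{du\,du'}{|b^\pm(u)-b^\pm(u')|}.$$

Let $\tau_0=0$, and let $\tau_{k+1}$ be the first time after $\tau_k$ at which $b^\pm$ is at distance one from $b^\pm(\tau_k)$. Put

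$$R^\pm=\#\{k\ge0:\tau_k\le\tfrac12\},\qquad Y^\pm=4Q^\pm+2R^\pm .$$

The hypotheses of Lemma 9 hold with $z_i=x_i(m_J)/\sqrt\ell$ and $Y_i=\max(Y^+,Y^-)$, where $\Gamma_i$ is the rescaled range of the path.

Under $\mathbb W$ we have

$$\mathbb E_{\mathbb W}\,e^{c(Y^+)^2}\le C.\tag{5.2}$$

For $Q^+$, Gaussian tails follow from (3.2) and Jensen's inequality. For $R^+$, the exit time from the unit ball satisfies

$$\mathbb Ee^{-\lambda\tau_1}=\frac{\sqrt{\lambda/\kappa_i}}{\sinh\sqrt{\lambda/\kappa_i}}\le2e^{-\sqrt\lambda/2}.$$

Taking $\sqrt\lambda=k/2$ gives $\mathbb W(\tau_k\le\frac12)\le2^ke^{-k^2/8}$.

Let $\Xi_J$ be the logarithm of the average of $e^{-4\beta\mathcal E_J}$ over all reversals. Lemma 6, with $G_J=e^{-4\beta\mathcal E_J-\Xi_J}$, shows that

$$A^0=\tfrac12\sum_J(-4\beta\mathcal E_J-\Xi_J)$$

is admissible.

Write $\rho_{i,J}=\rho_i(\sqrt\ell;X(m_J))$. By Lemma 9,

$$\Xi_J\le\sum_i(\gamma_{i,J}^++\gamma_{i,J}^-),\qquad \gamma^\pm_{i,J}=C\beta\,(Y^\pm_{i,J})^2\min\{1,\beta\rho_{i,J}(Y_{i,J}^\pm)^7\}.$$

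Omitting the indices, we have

$$e^{\gamma^+}-1\le C\beta\min\{1,\beta\rho\}\,(Y^+)^9e^{C\beta(Y^+)^2}.$$

The number $\rho_{i,J}$ is $\mathscr G_{m_J}$-measurable. For small $\beta_0$, Lemma 7 and (5.2) therefore give

$$\log\mathbb E_{\mathbb P}\big[e^{\gamma^+_{i,J}}\mid\mathscr G_{m_J}\big]\le c_{i,J}:=Ce^{\ell/8}\beta\min\{1,\beta\rho_{i,J}\}.$$

Put $A^\pm=\sum_{J,i}(\gamma^\pm_{i,J}-c_{i,J})$. Under $\mathbb P$ the paths remain independent given $\mathscr G_{m_J}$. Conditioning at the midpoints, from the last to the first, gives $\mathbb E_{\mathbb P}e^{A^+}\le1$. So $A^+$ is admissible. Since $\mathbb M$ is invariant under time reversal, $A^-$ is admissible too.

For large $C_1$, the admissible functional $\frac12A^0+\frac14A^++\frac14A^-$ dominates (5.1). $\square$

### 5.2 Haar expansion

Let $L>0$ have density $\frac12L^2e^{-L}$. Given $L$, let $\theta$ be uniform on $[0,L)$. Write $\mathbf E$ for the average over $(L,\theta)$. The grid $\theta+L\mathbb Z$ divides $\mathbb R$ into cells, and

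$$\mathbf E\big[L^{-1}\mathbf 1(s,t\text{ lie in one cell})\big]=\tfrac12\int_0^\infty e^{-L}(L-|t-s|)_+\,dL=\tfrac12e^{-|t-s|}.\tag{5.3}$$

Let $\mathcal D_n$ consist of the windows, of length $\ell_n=2^{-n}L$, obtained by bisecting $n$ times the cells contained in $[0,T]$. Put

$$\Sigma_n=\sum_{J\in\mathcal D_n}\ell_n^{-1}\iint_{J^2}v .$$

Let $h_J$ equal $1$ on the right half of $J$ and $-1$ on the left half. Then

$$\Sigma_{n+1}-\Sigma_n=\sum_{J\in\mathcal D_n}\ell_n^{-1}\iint_{J^2}h_J(s)h_J(t)v(s,t)\,ds\,dt=\sqrt{\ell_n}\sum_{J\in\mathcal D_n}\mathcal E_J .$$

Almost surely the paths do not collide, so $v$ is continuous near the diagonal. Hence $\Sigma_n$ converges, uniformly in $(L,\theta)$, to a limit that is at most $\int_0^Tv(t,t)\,dt$.

If $s,t\in[0,T]$ lie in a cell that is not contained in $[0,T]$, then $L\ge\max(s,t)$ or $L\ge T-\min(s,t)$. Also $\mathbf E[L^{-1}\mathbf 1(L\ge u)]\le e^{-u/2}$. So (5.3) gives

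$$A_T\le B_T-\alpha\lim_{k\to\infty}\mathbf E\sum_{n<k}\sqrt{\ell_n}\sum_{J\in\mathcal D_n}\mathcal E_J,\tag{5.4}$$

where

$$B_T=\alpha\iint_{[0,T]^2}\big(e^{-(s+t)/4}+e^{-(2T-s-t)/4}\big)v(s,t)\,ds\,dt .$$

Apply Proposition 10 to $\mathcal D_n$ with

$$\beta_n=3\alpha\,r_nL^{5/2}e^{-L/2}/p_n\le C\alpha .$$

Average over $n<k$, $L$ and $\theta$ with the weights $p_n\cdot\frac12e^{-L/2}\,dL\,d\theta/L$, whose total is at most one. The terms containing $\mathcal E_J$ give exactly three times the corresponding terms of (5.4).

For the remaining terms we use three observations.

- For $g\ge0$, the $\theta$-average of $\sum_{J\in\mathcal D_n}g(m_J)$ is at most $\ell_n^{-1}\int_0^Tg$.
- $p_n\beta_n/\ell_n=3\alpha r_n^{-1}L^{3/2}e^{-L/2}$.
- $\beta_n\rho_i(\sqrt{\ell_n})\le\beta_n(1+L)^3\rho_i(r_n)\le C\alpha r_n\rho_i(r_n)/p_n$.

Since $e^{\ell_n/8}\le e^{L/8}$, the $L$-integral converges. If $C_0$ is large, the remaining terms are therefore at least $-3\int_0^TW$. Letting $k\to\infty$, we conclude that

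$$3\Big(A_T-B_T-\int_0^TW(X(t))\,dt\Big)\quad\text{is admissible.}\tag{5.5}$$

### 5.3 Conclusion

The boundary term $B_T$ is bounded by a superposition of integrals $\int_k^{k+1}|x_i(t)-x_j(s)|^{-1}dt$ with $i\ne j$, of total weight at most $CN^2$. Condition on $x_j$ and use (3.2) and Jensen's inequality. This shows that every exponential moment of $B_T$ under $\mathbb W$ is bounded uniformly in $T$.

For $\eta>0$, Hölder's inequality and (2.2) then give

$$\int e^{3B_T}d\mathbb M\le C_{N,\eta}\exp\Big(T\sum_i\Big[e_i-\frac{E_1((1+\eta)\alpha/\sqrt{\kappa_i})}{1+\eta}\Big]\Big).$$

By continuity of $E_1$, the left side is at most $e^{o(T)}$ as $T\to\infty$ with $N$ fixed.

Let $b\in C_c^\infty(\mathbb R^{3N};\mathbb R^{3N})$ and $V=\frac1{24}(\operatorname{div}b+|b|^2)$. Then $-\frac18\Delta+3V\ge0$, so $-3\int_0^TV$ is admissible by Lemma 5. By (5.5) and Hölder's inequality with three equal exponents, (2.3) is at most $e^{o(T)}$. Since $F\otimes\Omega$ is strictly positive,

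$$H^\kappa+W+V\ge\sum_ie_i .$$

With $f=|\Psi|$ this says

$$\Big\langle\Psi,\Big(H^\kappa+W-\sum_ie_i\Big)\Psi\Big\rangle\ge\frac1{24}\int\big(|\nabla f|^2-|\nabla f-bf|^2\big).$$

Let $b\to\nabla f/f$ in $L^2(f^2dX)$, and recall that $\nabla f=0$ almost everywhere on $\{f=0\}$. This proves Theorem 4. $\square$

## 6. Proof of Theorem 2

Use Theorem 4 with all $\kappa_i=1$. To exclude binding it suffices to show, for each $i$ and almost all fixed positions of the other particles, that

$$W_i\le-\frac1{24}\Delta_i+\frac{U-2\alpha}2\sum_{j\ne i}\frac1{|x_{ij}|}\quad\text{on }L^2(\mathbb R^3).\tag{6.1}$$

**Upper bound on $U_c$.** Take $p_n=r_n/7$. Regard $g_n=r_n^{-3}\rho_i(r_n)$ as a function of $x_i$, and put $\Phi_n=g_n*(4\pi|\cdot|)^{-1}$. By Newton's theorem,

$$0<\Phi_n\le C\sum_{j\ne i}|x_{ij}|^{-1}.$$

Since $-\Delta\Phi_n=g_n$, expanding $\int|\nabla f-f\nabla\log\Phi_n|^2\ge0$ gives the Hardy inequality $g_n/\Phi_n\le-\Delta_i$.

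Bound each minimum in (2.1) by the geometric mean. For any $\delta>0$ we get

$$W_i\le C\sum_nr_n^{1/2}\sqrt{\alpha^3g_n}\le C\sum_nr_n^{1/2}\Big(\delta\frac{g_n}{\Phi_n}+\frac{\alpha^3}\delta\Phi_n\Big).$$

With $\delta$ small and fixed, (6.1) follows for $U\ge2\alpha+C\alpha^3$.

**Lower bounds at $U=2\alpha$.** Fix an integer $m\ge0$. Take $p_n=r_n/7$ for $n<m$, and $p_n=r_n/(7r_m)$ for $n\ge m$.

For $n\ge m$, the integral over $x_i$ of the $\frac32$ power of the $n$-th minimum in (2.1) is at most

$$\Big(\frac\alpha{r_n}\Big)^{1/2}\frac{\alpha^2}{p_n}\int\rho_i(r_n)\,dx_i\le C\alpha^{5/2}N\,r_m\,r_n^{3/2}.$$

So the sum of these terms has $L^{3/2}$ norm at most $C\big(N(\alpha r_m)^{5/2}\big)^{2/3}$. By Sobolev's inequality, this sum is dominated by $-\frac1{24}\Delta_i$ if $N(\alpha r_m)^{5/2}\le c$.

The choice $m=0$ proves the first half of (b). In general, take the least $m$ satisfying the condition. The terms with $n<m$ then sum to at most $C\alpha^2N^{2/5}$. Hence

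$$E_N(\alpha,2\alpha)\ge NE_1(\alpha)-C\alpha^2N^{7/5}\qquad(\alpha\le\alpha_0).\tag{6.2}$$

**Trial states.** For normalized symmetric $\psi\in H^1(\mathbb R^{3N})$ with one-particle density $\varrho$, put

$$G(\psi)=\tfrac12D(\varrho,\varrho)-\sum_{i<j}\langle\psi,|x_{ij}|^{-1}\psi\rangle .$$

Tensor $\psi$ with the optimal coherent state, and use $\langle\psi,|x_{ij}|^{-1}\psi\rangle\le\|\nabla_i\psi\|=N^{-1/2}\|\nabla\psi\|$. For $U\ge2\alpha$ this gives

$$E_N(\alpha,U)\le\|\nabla\psi\|^2-2\alpha G(\psi)+(U-2\alpha)N^{3/2}\|\nabla\psi\| .$$

The upper bound of [BFL] states that there are $c_1,N_0>0$ such that, for each $N\ge N_0$, some such $\psi$ has $\|\nabla\psi\|^2-G(\psi)\le-c_1^2N^{7/5}$. It follows that

$$G(\psi)\ge2c_1N^{7/10}\|\nabla\psi\| .$$

This inequality is invariant under dilations. Dilate so that $\|\nabla\psi\|=2c_1\alpha N^{7/10}$. For all $\alpha>0$ and $N\ge N_0$ we obtain

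$$E_N(\alpha,U)\le-c\alpha^2N^{7/5}+C(U-2\alpha)\,\alpha N^{11/5}.\tag{6.3}$$

For $\alpha\le1$ we have $NE_1\ge-2\alpha N$. So (6.3) proves the second half of (b).

Finally, take $N=\lceil C_2\alpha^{-5/2}\rceil$ with $C_2$ large, and then $U=2\alpha+c_2\alpha^3$ with $c_2$ small. By (6.3), $E_N(\alpha,U)<NE_1(\alpha)$. This is the lower bound in (a). $\square$

## 7. Proof of Theorem 1

It suffices to treat $U=2\alpha$. By Theorem 2(b) we may assume $N\ge3$.

Each spin component of an electronic state is antisymmetric in the positions of the spin-up particles, and also in those of the spin-down particles. Fix such a component $\Psi$ in the form domain. Write $j\sim i$ if $j\ne i$ has the same spin as $i$. Take $p_n=r_n/7$ and put

$$f=|\Psi|,\qquad\langle g\rangle=\int gf^2,\qquad \mathcal I=\int|\nabla f|^2,\qquad \mathcal K=\langle\Psi,(H_{2\alpha}-NE_1+W)\Psi\rangle .$$

Theorem 4 gives $\mathcal I\le24\mathcal K$. We shall prove

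$$\langle W\rangle\le C\alpha\,\mathcal K.\tag{7.1}$$

For small $\alpha$ this gives $\mathcal K-\langle W\rangle\ge0$, which is Theorem 1.

### Step 1. Reduction to counting close particles

Let $d_i=\min_{j\ne i}|x_{ij}|$ and $d_i^*=\min_{j\sim i}|x_{ij}|$, with $\min\emptyset=\infty$. Put

$$M(r)=\langle\#\{i:d_i\le r\}\rangle,\qquad M^*(r)=\langle\#\{i:d_i^*\le r\}\rangle .$$

We claim that

$$\sum_i\min\{1,\rho_i(r)\}\le C\sum_i\min\{1,(r/d_i)^6\}.$$

By scaling, take $r=1$. Each particle with $d_i\le1$ contributes at most one to the left side. The others contribute at most

$$2\sum_j\ \sum_{k\ne j:\ d_k\ge\max(1,d_j)}w(x_{jk}).$$

The points $x_k$ in the inner sum are at distance at least $\max(1,d_j)$ from each other and from $x_j$. So the inner sum is at most $C\max(1,d_j)^{-6}$, which proves the claim.

Summing over $n$ in (2.1) gives $W\le C\alpha\sum_i\min(d_i^{-1},d_i^{-6})$. By dyadic summation, (7.1) follows from

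$$M(r)\le Cr^{6/5}\mathcal K\quad(r\le1),\qquad M(r)\le Cr^3\mathcal K\quad(r\ge1).\tag{7.2}$$

We will use a consequence of the Poincaré–Sobolev inequality $\|u-\bar u\|_{L^6(B)}\le C\|\nabla u\|_{L^2(B)}$. For a ball $B\subset\mathbb R^3$ and subsets $A,A'\subset B$ of positive measure,

$$\frac1{|A|}\int_Au^2\le\frac C{|A'|}\int_{A'}u^2+C\big(|A|^{-1/3}+|A'|^{-1/3}\big)\int_B|\nabla u|^2.\tag{P}$$

As a first application, let $R\ge1$ and fix all particles except $i$. Choose a maximal $R$-separated subset of their positions. The balls of radius $2R$ about these points cover $\{d_i\le R\}$ and have bounded overlap. Apply (P) in each ball, with $A=B$ and $A'$ the concentric unit ball, and sum over $i$. The same argument works for equal spins. Thus

$$M(R)\le CR^3(M(1)+\mathcal I),\qquad M^*(R)\le CR^3(M^*(1)+\mathcal I).\tag{7.3}$$

### Step 2. Local control of the full kinetic energy

For Lipschitz functions $s_i:\mathbb R^{3N}\to[0,\frac14]$, we claim that

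$$\sum_i\int s_i^2|\nabla_i\Psi|^2\le C\mathcal K+\sum_i\big\langle\tfrac32|\nabla s_i|^2+C\alpha s_i^2\big\rangle .\tag{7.4}$$

For $S\subset\{1,\dots,N\}$ let

$$\Theta_S=\prod_{i\in S}s_i\prod_{i\notin S}(1-s_i^2)^{1/2}.$$

Then $\sum_S\Theta_S^2=1$, $\ \sum_{S\ni i}\Theta_S^2=s_i^2$, and $\sum_S|\nabla\Theta_S|^2=\sum_i|\nabla s_i|^2/(1-s_i^2)$.

Apply Theorem 4 to $\Theta_S\Psi$, with $\kappa_i=\frac14$ on $S$ and $\kappa_i=1$ elsewhere. Since $E_1(2\alpha)-E_1(\alpha)\ge-C\alpha$, the IMS localization formula gives

$$\mathcal K+\tfrac{16}{15}\sum_i\langle|\nabla s_i|^2\rangle\ge\tfrac34\sum_i\sum_{S\ni i}\|\nabla_i(\Theta_S\Psi)\|^2-C\alpha\sum_i\langle s_i^2\rangle .$$

Pointwise,

$$\sum_{S\ni i}|\nabla_i(\Theta_S\Psi)|^2\ge s_i^2|\nabla_i\Psi|^2+2s_if\,\nabla_is_i\cdot\nabla_if\ge s_i^2|\nabla_i\Psi|^2-|\nabla_if|^2-\tfrac1{16}|\nabla s_i|^2f^2 .$$

Since $\frac43\cdot\frac{16}{15}+\frac1{16}<\frac32$, (7.4) follows.

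### Step 3. Equal spins

Let $L\ge2$ be a large constant, to be fixed below, and assume $\alpha\le L^{-3}$. Put

$$\mu=L^{-2},\qquad m_i=1+\sum_{j\sim i}e^{-\mu|x_{ij}|}.$$

Then $|\nabla\log m_i|\le\sqrt2\,\mu$, and

$$\#\{j\sim i:|x_{ij}|\le2L\}\le e\,m_i.\tag{7.5}$$

Let $\chi$ be the continuous function that equals $\min(1,r^{-2/3})$ on $[0,L]$, is affine on $[L,2L]$, and vanishes beyond $2L$. Choose

$$s_i^2=\frac1{64\,m_i}\sum_{j\sim i}\chi(|x_{ij}|)^2 .$$

Then $s_i\le\frac14$ by (7.5), and

$$|\nabla s_i|^2\le\frac2{64\,m_i}\sum_{j\sim i}\big(|\chi'|+\tfrac\mu2\chi\big)^2(|x_{ij}|).$$

If $i\sim j$, then $\Psi$ is odd in $y=x_{ij}$ when $x_i+x_j$ and the other positions are fixed. Also $|\nabla_i\Psi|^2+|\nabla_j\Psi|^2\ge2|\nabla_y\Psi|^2$. On each sphere $|y|=r$, oddness gives

$$\int|\nabla_y\Psi|^2\ge2r^{-2}\int|\Psi|^2 .$$

For $r\le2L$, all values of $m_i$ and $m_j$ on this sphere agree up to a factor $e^{C/L}$. Hence (7.4) yields

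$$\sum_i\sum_{j\sim i}\Big\langle\frac{u(|x_{ij}|)}{m_i}\Big\rangle\le C\mathcal K,\qquad u=2e^{-C/L}\frac{\chi^2}{r^2}-3\big(|\chi'|+\tfrac\mu2\chi\big)^2-C\alpha\chi^2 .$$

On $[0,L]$ we have $|\chi'|\le\frac23\chi/r$, so $u\ge\chi^2/(2r^2)$ there if $L$ is large. On $[L,2L]$ we have $u\ge-CL^{-10/3}$. With

$$\Pi(R)=\sum_i\big\langle m_i^{-1}\#\{j\sim i:|x_{ij}|\le R\}\big\rangle,$$

we conclude that

$$\Pi(1)\le C\mathcal K+CL^{-10/3}\,\Pi(2L).$$

For each pair $i\sim j$, apply (P) in the variable $x_i$, with $A=B=B(x_j,2L)$ and $A'=B(x_j,1)$. On $B$ the weight $m_i$ varies by a bounded factor. Summing and using (7.5) gives

$$\Pi(2L)\le CL^3(\Pi(1)+\mathcal I).$$

The constants so far do not depend on $L$. Since $10/3>3$, we can now fix $L$ so large that $\Pi(1)\le C\mathcal K$.

Next we pass from $\Pi(1)$ to $M^*(1)$. Let $k_i=\#\{j\sim i:|x_{ij}|\le1\}$ and $\mathcal A=\{i:k_i\ge1\}$. We claim that

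$$\sum_{i\in\mathcal A}m_i/k_i\le C|\mathcal A| .$$

Particles of one spin outside $\mathcal A$ are $1$-separated, so they contribute at most $C$ to each $m_i$. For fixed $j\in\mathcal A$ we have $\sum_{i\in\mathcal A,\,i\sim j}e^{-\mu|x_{ij}|}/k_i\le C$, because the sum of $1/k_i$ over such $i$ in any cube of diameter one is at most $2$. This proves the claim.

By Cauchy–Schwarz, $|\mathcal A|\le C\sum_ik_i/m_i$. Hence $M^*(1)\le C\,\Pi(1)$, and (7.3) gives

$$M^*(R)\le CR^3\mathcal K\qquad(R\ge1).\tag{7.6}$$

For short distances, apply (7.4) with $s_i=\frac14\min\{1,(3-d_i^*)_+\}$. By (7.6),

$$\sum_i\int\mathbf 1(d_i^*\le2)\,|\nabla_i\Psi|^2\le C\mathcal K.\tag{7.7}$$

We now use the local exclusion argument of Dyson and Lenard [DL]. Tile $\mathbb R^3$ by cubes of side $2r\le1$. If a cube contains $k\ge2$ particles of one spin, then each has $d_i^*\le2$. By antisymmetry, their Neumann kinetic energy is at least $(k-1)\pi^2/(2r)^2$.

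Two points at distance at most $r$ share a cube for at least one eighth of the translates of the tiling. Averaging over translates and using (7.7) gives $M^*(r)\le Cr^2\mathcal K$ for $r\le\frac12$. Together with (7.6),

$$M^*(r)\le Cr^2\mathcal K\qquad(0<r\le32).\tag{7.8}$$

### Step 4. Arbitrary spins

Let $\delta_j^i$ be the distance from $x_j$ to the nearest particle other than $i$ and $j$. It does not depend on $x_i$. For fixed $i$, the open balls $B(x_j,\delta^i_j/2)$ are disjoint.

Let $r\le R/2$. Call $i$ *exceptional* if $|x_{ij}|\le r$ and $\delta_j^i\le R$ for some $j$. Then three particles lie in $B(x_i,2R)$, and two of them have equal spin. So $x_i$ is within $2R$ of a particle with $d^*\le4R$. A ball of radius $2R$ contains at most two particles with $d^*>4R$. Hence the exceptional particles contribute at most $3M^*(4R)$ to $M(r)$.

For the other particles, apply (P) in $x_i$ with $A=B(x_j,r)$ and $A'=B=B(x_j,R/2)$, for each $j$ with $\delta^i_j>R$. We obtain

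$$M(r)\le3M^*(4R)+C(r/R)^3M(R)+Cr^2\mathcal I.\tag{7.9}$$

It remains to prove

$$M(1)\le C\mathcal K.\tag{7.10}$$

Indeed, (7.10) and (7.3) give the second half of (7.2). For small $r$, the first half follows from (7.8)–(7.10) with $R=r^{3/5}$. For the remaining $r\le1$ it follows from (7.10) alone.

To prove (7.10), repeat the preceding argument with $r=1$ and $R=8$. This time take $B=B(x_j,\delta_j^i/2)$, and let $A'$ be the shell $\delta_j^i/4\le|x-x_j|<\delta_j^i/2$. This gives

$$M(1)\le3M^*(32)+C\mathcal I+C\langle\Sigma\rangle,\qquad \Sigma=\sum_{i\ne j}(\delta_j^i)^{-3}\,\mathbf 1\big(\delta_j^i>8,\ \tfrac14\delta_j^i\le|x_{ij}|<\tfrac12\delta_j^i\big).$$

Consider a pair $(i,j)$ that contributes to $\Sigma$, and write $\delta=\delta_j^i$. Then $i$ and $j$ are each other's unique nearest neighbors. Let $k$ be a third particle with $|x_{jk}|=\delta$. Define an equal-spin pair $(p,q)$ as follows.

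- If $i\sim j$, let $(p,q)=(i,j)$.
- Otherwise let $p=k$, and let $q$ be the member of $\{i,j\}$ with the same spin as $k$. Then $\delta_q^p=|x_{ij}|$.

In both cases $2<\delta_q^p\le\delta$ and $|x_{pq}|\le6\delta_q^p$. Since $q$ determines $\{i,j\}$, each $(p,q)$ arises at most twice. Therefore

$$\Sigma\le2\sum_p\sum_{q\sim p}(\delta_q^p)^{-3}\,\mathbf 1\big(\delta_q^p>2,\ |x_{pq}|\le6\delta_q^p\big).$$

Fix all positions except $x_p$. For $\delta=\delta_q^p>2$, two applications of (P) give

$$\delta^{-3}\int_{B(x_q,6\delta)}f^2\le C\int_{B(x_q,1)}f^2+C\int_{B(x_q,\delta/2)}|\nabla_pf|^2+\frac C\delta\int_{B(x_q,6\delta)}|\nabla_pf|^2 .$$

The balls in each of the first two integrals on the right are disjoint as $q$ varies. By packing, a given point lies in boundedly many balls $B(x_q,6\delta_q^p)$ with $\delta_q^p$ in a given dyadic range. So the weights in the last term have a bounded sum over $q$.

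Hence $\langle\Sigma\rangle\le C(M^*(1)+\mathcal I)\le C\mathcal K$. This proves (7.10), and with it Theorem 1. $\square$

## 8. Proof of Theorem 3

The upper bound on $E_N(\alpha,2\alpha)$ follows from (6.3) and from $E_N\le NE_1\le-c(\alpha+\alpha^2)N$. For $\alpha\le\alpha_0$, the lower bounds follow from (6.2), Theorem 1 and the lower bound on $E_1$.

Let $\alpha>\alpha_0$ and $t=\alpha_0/\alpha$. By dilation, $t^{-2}$ times the Hamiltonian with parameters $(\alpha_0,2\alpha_0)$ is unitarily equivalent to

$$\sum_i\big(-\Delta_i-t^{-1}\sqrt\alpha\,\phi(x_i)\big)+t^{-2}\mathcal N+\sum_{i<j}\frac{2\alpha}{|x_{ij}|}.$$

Realize the field in this operator on $\mathcal F\otimes\mathcal F$, with annihilation operators $t\,a_k\otimes1+\sqrt{1-t^2}\;1\otimes a_k$. This does not change the bottom of the spectrum. The expectation of the resulting operator in $\Psi\otimes\Omega$ is exactly $\langle\Psi,H_{2\alpha}\Psi\rangle$ at coupling $\alpha$. Hence

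$$E_N(\alpha,2\alpha)\ge(\alpha/\alpha_0)^2\,E_N(\alpha_0,2\alpha_0),$$

and the same holds for $E_N^{\rm el}$. Both lower bounds follow. $\square$
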